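\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\ba}{\mathbf a}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\nb}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\loc}{\mathrm{loc}}
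\newcommand{\uloc}{\mathrm{uloc}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title{Localization and prescription of Type I singularities for finite and infinite energy solutions to the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a single Type I singularity of the three-dimensional Navier-Stokes equations can be transplanted to the unforced Cauchy problem. The singularity need only be defined locally, it may be driven by a bounded force, and no self-similarity or stability is assumed. Its existence is equivalent to each of the following:
(1) Type I blow-up from smooth compactly supported data, and from smooth periodic data;
(2) the existence of a forward discretely self-similar local energy solution with a Type I singular point;
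(3) the existence of local energy solutions, with data in the Morrey space $M^{2,1}$, that have Type I singularities on any prescribed, sufficiently sparse set satisfying a packing condition. The packing condition is necessary.
Consequently, one Type I singularity makes eventual, initial and far-field regularity all fail for large critical data.
\end{abstract}

\section{Introduction}

We consider the Navier-Stokes equations for a velocity $u$ and a pressure $p$,
\begin{equation}\label{NS}
\pd_tu-\Delta u+u\cdot\nb u+\nb p=0,\qquad \div u=0,
\end{equation}
in $\R^3\times(0,\infty)$, with a divergence free initial datum $u_0$. A distributional solution is \emph{suitable} in an open set if, locally, $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ and $p\in L^{3/2}$, and if
\begin{equation}\label{LEI}
2\iint|\nb u|^2\phi\le\iint|u|^2(\pd_t\phi+\Delta\phi)+(|u|^2+2p)\,u\cdot\nb\phi
\end{equation}
for all test functions $\phi\ge0$ \cite{CKN}. For $u_0\in L^2$, Leray's construction \cite{Leray} gives a global suitable solution that is smooth after a finite time. Lemari\'e-Rieusset \cite{LR} extended the notion of suitable solution to data of infinite energy. We use his class in the form given by Bradshaw and Tsai \cite{BT}.

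\begin{definition}[Local energy solutions]\label{def}
Let $u_0\in L^2_\uloc$ be divergence free. We write $u\in\cN(u_0)$ if there is $p\in L^{3/2}_\loc(\R^3\times[0,\infty))$ such that:
\begin{enumerate}
\item $(u,p)$ is suitable in $\R^3\times(0,\infty)$;
\item $\esssup_{t<T}\|u(t)\|_{L^2_\uloc}$ and $\sup_x\|\nb u\|_{L^2(B_1(x)\times(0,T))}$ are finite for all $T<\infty$;
\item $u$ is weakly continuous in $L^2_\loc$, and $u(t)\to u_0$ in $L^2_\loc$ as $t\to0$;
\item on each ball $B_{2r}(x_0)$, up to a function of time,
\[
p=\cR_i\cR_j(1_{B_{4r}(x_0)}u_iu_j)+\int_{|y-x_0|>4r}\big(K_{ij}(x-y)-K_{ij}(x_0-y)\big)u_iu_j(y)\,dy,
\]
where $\cR_i$ are the Riesz transforms and $K_{ij}$ is the kernel of $\cR_i\cR_j$.
\end{enumerate}
\end{definition}

For $z=(x,t)$ let $Q_r(z)=B_r(x)\times(t-r^2,t)$. The point $z$ is \emph{singular} if $u$ is unbounded in every $Q_r(z)$. Set
\[
N^0_r=\sup_{x}\frac1r\int_{B_r(x)}|u_0|^2,\qquad \|u_0\|_{M^{2,1}}^2=\sup_{r>0}N^0_r .
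\]
It is shown in \cite{BT} that there are no singular points at large times (\emph{eventual regularity}) if $N_r^0$ is small for large $r$, and none at small times (\emph{initial regularity}) if $N^0_r$ is small for small $r$. The case of large data is left open. Bradshaw and Tsai \cite{BT1,BT} propose a singular forward discretely self-similar solution, if there is one, as a counterexample to eventual regularity. They also suggest that for data in $M^{2,1}$ the singular set may be unbounded in space, so that \emph{far-field regularity} fails.

Any such counterexample contains a singularity of the unforced equations. The converse is less clear. One can superpose rescaled copies of a datum that blows up, but the copies perturb one another, and an arbitrarily small perturbation may destroy a singularity. Also, after the first singular time the solution is only weak, and it may be neither unique nor continuous in the data. We prove the converse for singularities of Type I.

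A singular point $(x_0,t_0)$ is called a \emph{Type I point} if
\[
|u(x,t)|\le\frac{M}{|x-x_0|+\sqrt{t_0-t}}\quad\text{in }Q_r(x_0,t_0)
\]
for some $M$ and $r$. Our results are organized around the following statement.
\begin{quote}
{\bf (A)} There is a nonzero mild solution $U$ of \eqref{NS} in $\R^3\times(-\infty,0)$ such that $|U(x,t)|\le M(|x|+\sqrt{-t})^{-1}$ for some $M$.
\end{quote}

\begin{theorem}[Localization]\label{thm.equiv}
The following are equivalent.
\begin{enumerate}
\item For some bounded external force, the forced equations have a suitable solution in $Q_1(0,0)$, with $p\in L^{3/2}(Q_1(0,0))$, for which $(0,0)$ is a Type I point.
\item Statement {\rm(A)} holds.
\item For some divergence free $u_0\in C_c^\infty(\R^3)$, the classical solution of \eqref{NS} exists for $0\le t<1$ and has exactly one singular point at $t=1$, which is a Type I point.
\item Some spatially periodic suitable solution of \eqref{NS} with smooth initial datum has a Type I point.
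\item Some discretely self-similar local energy solution has a Type I point at a positive time.
\end{enumerate}
\end{theorem}

Passing from 1 to 2 is the usual rescaling argument; compare Koch, Nadirashvili, Seregin and \v Sver\'ak \cite{KNSS}. The closest earlier result is due to Albritton and Barker \cite{AlBa}. With Type I measured by scaled energies, they show that an ancient solution produces a singular suitable solution in a cylinder. The new implications here lead from 2 to the Cauchy problem. The main difficulty is that cutting off a solution creates a force, which is why many of the implications in Tao's study of localization \cite{Tao} concern the forced equations.

We do not prove (A). Blow-up with a smooth force was recently obtained by OpenAI \cite{OAI}, see also Lei and Ren \cite{LeRe}, but that singularity is of Type II. According to \cite[\S1.3]{LeRe}, Alp\"oge and Buckmaster have announced unforced Type I blow-up from smooth data, through a backward discretely self-similar profile. A nonzero profile of this kind gives (A) if it decays like $|x|^{-1}$, and by Chae and Wolf \cite{ChWo} this decay holds whenever the solution is continuous in time with values in some $L^q$, $3\le q<\infty$. We know the announcement only from \cite{LeRe} and do not use it. We claim no priority for statement 3 in the discretely self-similar case.

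Our second theorem says where singularities can be placed. Let $Z=\{(x_j,t_j)\}$ be a finite or countable subset of $\R^3\times(0,\infty)$, and let $r_j=\sqrt{t_j}$. Define its packing constant by
\[
\|Z\|=\sup_{x\in\R^3,\ r>0}\ \frac1r\sum_{|x_j-x|<r,\ r_j<r}r_j .
\]
We call $Z$ \emph{$\La$-sparse} if, for every $j$,
\begin{equation}\label{sparse}
\sum\big\{r_i:\ i\ne j,\ r_i\le r_j,\ |x_i-x_j|\le\La r_j\big\}\le r_j/\La .
\end{equation}

\begin{theorem}[Prescribed singular points]\label{thm.prescribe}
Assume {\rm(A)}. There are constants $K$ and $C$, and for each $N\ge1$ a number $\La$, with the following property. If $Z$ is $\La$-sparse and $\|Z\|\le N$, then there are a divergence free $u_0\in M^{2,1}$ and $u\in\cN(u_0)$ such that every point of $Z$ is a Type I point of $u$. The datum satisfies
\begin{equation}\label{data}
|u_0|\le C\sum_jr_j^{-1}1_{B_{Kr_j}(x_j)},\qquad \|u_0\|_{M^{2,1}}^2\le CN,\qquad \|u_0\|_{L^2}^2\le C\sum_jr_j,
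\end{equation}
and it is smooth if $\inf r_j>0$. If all $t_j$ equal $1$, then also
\begin{equation}\label{sametime}
|u(x,t)|\le C_N+\frac{C_N}{\inf_j|x-x_j|+\sqrt{1-t}},\qquad 0<t<1 .
\end{equation}
\end{theorem}

When \eqref{sametime} holds, $u$ is the only local energy solution up to time $1$, by weak-strong uniqueness \cite[Theorem 14.7]{LR2}, and $Z$ is its entire singular set up to that time. In general we construct one solution, and it may have other singular points. The packing condition cannot be removed. The next statement does not use (A).

\begin{theorem}[Necessity of the packing condition]\label{thm.packing}
Let $u_0\in M^{2,1}$ and $u\in\cN(u_0)$. If $Z$ is a $2$-sparse set of singular points of $u$, then $\|Z\|\le C$ and $\sum_jr_j\le C\|u_0\|_{L^2}^2$, where $C$ depends only on $\|u_0\|_{M^{2,1}}$.
\end{theorem}

\begin{corollary}[Failure of eventual, initial and far-field regularity]\label{cor}
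Assume {\rm(A)}.
\begin{enumerate}
\item There are a smooth $u_0$ with $|u_0|\le C(1+|x|)^{-1}$ and $u\in\cN(u_0)$ such that $u$ is singular at $x=0$ at a sequence of times tending to infinity.
\item There is a suitable Leray-Hopf solution with datum in $L^2\cap L^{3,\infty}$ whose singular points accumulate at every point of $\R^3\times\{0\}$.
\item There is a smooth bounded $u_0\in M^{2,1}$ whose solution is regular for $t<1$ and has singular set $\{k\la e_1:k\in\Z\}$ at $t=1$, for some $\la>0$.
\end{enumerate}
\end{corollary}

Equivalently, a proof of any one of these three regularity properties for all data in $M^{2,1}$ would exclude every Type I point.

Recall that $u$ is $\la$-DSS (discretely self-similar) if $u(x,t)=\la u(\la x,\la^2t)$ for a fixed $\la>1$. Gruji\'c \cite{Gr} proved that self-similar local energy solutions are smooth. Regularity is also known for $\la$-DSS solutions with data in $L^{3,\infty}$ when $\la$ is close to $1$ \cite{KMT}, and for small data \cite{BT}. Under (A) it fails for every large $\la$.

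\begin{theorem}[Singular DSS solutions]\label{thm.dss}
Assume {\rm(A)}. There are $C$ and $x_*\ne0$ such that, for every sufficiently large $\la$, there are a $\la$-DSS datum $u_0\in C^\infty(\R^3\setminus\{0\})$ with $|u_0|\le C|x|^{-1}$ and a $\la$-DSS solution $u\in\cN(u_0)$ with Type I points at $(\la^kx_*,\la^{2k})$ for all $k\in\Z$.
\end{theorem}

The proofs have three steps. First, ancient solutions as in (A) form a compact dynamical system under scaling. By the multiplicative ergodic theorem, one of them is stable up to finitely many directions, even in the presence of a force. This step follows Ruelle's stable manifold theory \cite{Ru}. Second, we convert this stability into a continuous map $\Phi$, defined on arbitrary fields in a fixed cylinder, whose vanishing forces a singularity. Third, we solve $\Phi=0$ for mollified equations by a fixed point theorem and pass to the limit. No uniqueness or continuous dependence for weak solutions is needed.

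Truncating a self-similar solution by means of its linearization is a familiar idea; see Jia and \v Sver\'ak \cite{JS2} and Elgindi, Ghoul and Masmoudi \cite{EGM}. Blow-up at finitely many prescribed points was obtained for a nonlinear heat equation by Merle \cite{Me}. The scale invariant mollification in Section \ref{sec.dss} is taken from \cite{BT1}.

Sections \ref{sec.stable} and \ref{sec.test} contain the first two steps. Theorems \ref{thm.prescribe} and \ref{thm.packing} are proved in Section \ref{sec.prescribe}, Theorem \ref{thm.dss} in Section \ref{sec.dss}, Theorem \ref{thm.equiv} in Section \ref{sec.equiv}, and the corollary in Section \ref{sec.cor}. Standard compactness arguments are collected in an appendix.

\section{Stability of ancient solutions}\label{sec.stable}

We assume (A) and fix $M$. Let $X$ be the space of divergence free fields in $L^6(\R^3)$, with norm $\|\cdot\|$, and let $\mathbb P$ be the Leray projection. The kernel of $e^{t\Delta}\mathbb P\div$ is bounded by $C(|x|+\sqrt t)^{-4}$, so
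\begin{equation}\label{oseen}
\|e^{t\Delta}\mathbb P\div F\|\le C\min\big\{t^{-1/2}\|F\|_{L^6},\ t^{-3/4}\|F\|_{L^3}\big\}.
\end{equation}
We use the rescalings
\[
\si U(x,t)=\tfrac12U(x/2,t/4),\qquad S\xi(x)=\tfrac12\xi(x/2).
\]
Note that $\|S\xi\|=\kappa\|\xi\|$ with $\kappa=2^{-1/2}$.

By \eqref{oseen} there is $c_1>0$ with the following property: if a mild solution satisfies $\|U(s)\|<c_1|s|^{-1/4}$ at some $s<0$, then $\|U(t)\|\le2\|U(s)\|$ for $s\le t<0$. Let $\Omega$ be the set of mild solutions in $\R^3\times(-\infty,0)$ such that
\begin{equation}\label{Omega}
|U(x,t)|\le M(|x|+\sqrt{-t})^{-1},\qquad \|U(t)\|\ge c_1|t|^{-1/4}\qquad\text{for all }t<0,
\end{equation}
with the topology of locally uniform convergence.

\begin{lemma}\label{lem.Omega}
$\Omega$ is a nonempty compact metrizable space, and $\si$ is a homeomorphism of $\Omega$.
\end{lemma}

\begin{proof}
Bounded mild solutions have bounded derivatives \cite[\S4]{KNSS}. Hence the mild solutions that obey the first bound in \eqref{Omega} form a compact set. In this set, convergence implies convergence in $L^6\cap L^\infty$, locally uniformly in $t$. So $\Omega$ is closed. Both conditions in \eqref{Omega} are scale invariant.

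Let $U$ be given by (A). If the second bound failed along a sequence $s_k\to-\infty$, then $\|U(t)\|\le2c_1|s_k|^{-1/4}\to0$ for each $t$, and $U$ would vanish. So that bound holds for all sufficiently negative times, and any limit point of $\si^{-n}U$ as $n\to\infty$ lies in $\Omega$.
\end{proof}

Fix $U\in\Omega$ and $I=[-1,-1/4]$. The field $U+w$ is a mild solution on $I$ with force $g$ and $w(-1)=\xi$ if
\begin{equation}\label{pert}
w(t)=e^{(t+1)\Delta}\xi+\int_{-1}^te^{(t-s)\Delta}\mathbb P\big[g-\div(U\otimes w+w\otimes U+w\otimes w)\big]\,ds .
\end{equation}
We measure forces in $L^1_tL^6_x$ and denote this norm also by $\|g\|$. Let $L(U)\xi$ be the value at $t=-1/4$ of the solution of the linear equation obtained by deleting $g$ and $w\otimes w$. Since $|U|\le2M$ on $I$, estimate \eqref{oseen}, Gr\"onwall's inequality and the contraction principle give $\delta_0>0$, independent of $U$, such that the following holds. If $\|\xi\|+\|g\|\le\delta\le\delta_0$, then \eqref{pert} has a unique solution in $C(I;X)$, of norm at most $C\delta$. Moreover $w(-1/4)=L(U)\xi+F_U(\xi,g)$, where $F_U(0,0)=0$ and, for two pairs of size at most $\delta$,
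\begin{equation}\label{lip}
\|F_U(\xi,g)-F_U(\xi',g')\|\le C\delta\|\xi-\xi'\|+C\|g-g'\| .
\end{equation}

Let $A(U)=SL(U)$. This operator depends continuously on $U$ in operator norm. It is the sum of $Se^{3\Delta/4}$, whose norm is at most $\kappa$, and a compact operator. Indeed, for $\|\xi\|\le1$ the integral term in the linear equation is bounded in $W^{1/2,6}$, because $(t-s)^{-3/4}$ is integrable. Its $L^6$ tails are uniformly small, by the decay of $U$ and of the kernel.

We now recall the multiplicative ergodic theorem. It is due in infinite dimensions to Ruelle \cite{Ru}, Thieullen \cite{Th} and Lian and Lu \cite{LL}. We use the version of Gonz\'alez-Tokman and Quas \cite{GQ}, which does not require the operators to be injective.

\begin{lemma}[Multiplicative ergodic theorem]\label{lem.met}
Let $\si$ be a homeomorphism of a compact metric space $\Omega$, with an ergodic invariant probability measure. Let $A$ be a continuous map from $\Omega$ to the bounded operators on a separable Banach space. Assume that each $A(U)$ is a compact perturbation of an operator of norm at most $\kappa<1$, and write $A^{(n)}(U)=A(\si^{n-1}U)\cdots A(U)$. Then there are $\ga\in(\kappa,1)$, an integer $m\ge0$ and, on an invariant set of full measure, a measurable family of projections $P(U)$ of rank $m$ with these properties. We have $P(\si U)A(U)=A(U)P(U)$. The operator $A(U)$ maps the range $E(U)$ of $P(U)$ onto $E(\si U)$. Finally, $(1+\|P(\si^nU)\|)^{1/n}\to1$, and
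\[
\limsup_{n\to\infty}\|A^{(n)}(U)|_{\ker P(U)}\|^{1/n}<\ga,\qquad
\limsup_{n\to\infty}\|(A^{(n)}(U)|_{E(U)})^{-1}\|^{1/n}<\ga^{-1}.
\]
\end{lemma}

Here $\log\ga$ is any number in $(\log\kappa,0)$ that is not a Lyapunov exponent, and $E$ is the sum of the finitely many Oseledets spaces with larger exponents. The case $m=0$ is allowed in everything that follows.

\begin{proposition}[Stability in finite codimension]\label{prop.stable}
There exist $U\in\Omega$, $\beta\in(0,1/4)$, $\delta_1>0$, a bounded linear map $\ell:X\to\R^m$ with $\ell L(U)$ onto, and a continuous map $h$ into $\R^m$, defined for $\xi\in X$ and $g\in L^1(-1/4,0;L^6)$ with $\|\xi\|+\|g\|\le\delta_1$, such that
\begin{equation}\label{hbound}
|h(\xi,g)|\le C(\|\xi\|^2+\|g\|)
\end{equation}
and the following holds. If $\ell\xi=h(\xi,g)$, then the mild solution $v$ with force $g$ and $v(-1/4)=U(-1/4)+\xi$ exists on $[-1/4,0)$, and
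\begin{equation}\label{rate}
\|v(t)-U(t)\|\le C|t|^{-1/4+\beta}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem.Omega} and the Krylov-Bogolyubov theorem, $\si$ has an ergodic invariant probability measure on $\Omega$. Apply Lemma \ref{lem.met} and write $\ga=4^{-\beta}$. The functions
\[
C_s(U)=1+\sup_{n\ge0}\ga^{-n}\|A^{(n)}(U)|_{\ker P(U)}\|,\qquad
C_u(U)=1+\sup_{n\ge0}\ga^{n}\|(A^{(n)}(U)|_{E(U)})^{-1}\|
\]
are finite almost everywhere. Since $A$ is bounded, $C_s(U)\le CC_s(\si U)$ and $C_u(\si U)\le CC_u(U)$. If $f$ is measurable and finite and $f\circ\si-f$ is bounded on one side, then $f(\si^nU)/n$ has a limit almost everywhere by Birkhoff's theorem, and the limit is $0$ by recurrence. We can therefore fix $U$ so that $C_s$, $C_u$ and $\|P\|$ grow subexponentially along the orbit $\si^nU$, $n\ge0$.

Let $A_n$, $P_n$, $E_n$ and $F_n$ correspond to $\si^nU$. Define
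\[
G(n,k)=\begin{cases}A_{n-1}\cdots A_k(1-P_k),&n\ge k,\\
-(A_{k-1}\cdots A_n|_{E_n})^{-1}P_k,&n<k.\end{cases}
\]
Then $G(n+1,k)-A_nG(n,k)$ is the identity if $k=n+1$, and zero otherwise. Choose $\mu>1$ with $\mu\ga<1$ and $\mu\kappa<\ga$. By the choice of $U$,
\begin{equation}\label{green}
\|G(n,k)\|\le C\mu^k\ga^{n-k}.
\end{equation}

For $n\ge1$ and $t\in I$ let $g_n(x,t)=8^{-n}g(2^{-n}x,4^{-n}t)$, so that $\|g_n\|\le\kappa^n\|g\|$. Consider the system
\begin{equation}\label{LP}
w_n=G(n,1)S\xi+\sum_{k\ge1}G(n,k+1)SF_k(w_k,g_k),\qquad n\ge1,
\end{equation}
in the norm $\|w\|_*=\sup_n\ga^{-n}\|w_n\|$. By \eqref{lip} and \eqref{green}, the series has $*$-norm at most
\[
C\sum_k\mu^k\ga^{-k}\big(\ga^{2k}\|w\|_*^2+\kappa^k\|g\|\big)\le C(\|w\|_*^2+\|g\|).
\]
In the same way, on a small ball $\|w\|_*\le\delta$ it is Lipschitz in $w$ with constant $C(\delta+\|g\|)$, and Lipschitz in $g$. For small $\delta_1$, system \eqref{LP} thus has a unique small solution. It depends continuously on $(\xi,g)$, and $\|w\|_*\le C(\|\xi\|+\|g\|)$.

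The solution satisfies $w_{n+1}=A_nw_n+SF_n(w_n,g_n)$ and $w_1=(1-P_1)S\xi+h(\xi,g)$, where $h(\xi,g)\in E_1$ is the series in \eqref{LP} for $n=1$. This gives \eqref{hbound}. Identify $E_1$ with $\R^m$ and put $\ell=P_1S$. Then $\ell L(U)=P_1A_0$ is onto.

If $\ell\xi=h(\xi,g)$, then $w_1=S\xi$. By induction, $v$ exists on each interval $[-4^{-n},-4^{-n-1}]$, and $S^n(v-U)(-4^{-n})=w_n$. On this interval $\|v-U\|\le C\kappa^{-n}\ga^n$, which is \eqref{rate}.
\end{proof}

\section{A local test for singularity}\label{sec.test}

We first recall the a priori bound \cite[Lemma 2.1]{BT}, which goes back to \cite{LR,JS1}.

\begin{lemma}\label{lem.apriori}
Let $u\in\cN(u_0)$ and $r>0$, and set $T=c_0r^2\min\{1,(N_r^0)^{-2}\}$, where $c_0$ is universal. For each ball $B$ of radius $r$ there is a function $c(t)$ such that
\[
\esssup_{t<T}\int_B|u|^2+\int_0^T\!\!\int_B|\nb u|^2\le CrN^0_r,\qquad
\int_0^T\!\!\int_B|u|^3+|p-c|^{3/2}\le Cr^2(N_r^0)^{3/2}.
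\]
\end{lemma}

If $u_0\in L^2$, letting $r\to\infty$ shows that $u$ has finite energy and dissipation. Then $p=\cR_i\cR_j(u_iu_j)$ up to a function of time, and \eqref{LEI} shows that $u$ is a Leray-Hopf solution.

For a given center $z$ write
\[
\sC(r)=\frac1{r^2}\int_{Q_r(z)}|u|^3,\qquad \sD(r)=\frac1{r^2}\int_{Q_r(z)}|p|^{3/2}.
\]
The following facts are from \cite{CKN,Lin,LS}; the first is stated in this form in \cite[Lemma 2.3]{BT}.

\begin{lemma}[$\e$-regularity]\label{lem.eps}
Let $(u,p)$ be suitable in $Q_r(z)$. If $\e^3=\sC(r)+\sD(r)$ is below a universal constant, then $|\nb^ku|\le C_k\e r^{-1-k}$ in $Q_{r/2}(z)$ for all $k\ge0$. In any case, for $0<\theta\le1$,
\[
\sD(\theta r)\le C\theta\,\sD(r)+C\theta^{-2}\sC(r).
\]
\end{lemma}

Iterating the last inequality gives
\begin{equation}\label{Dbound}
\sD(r)\le C\,\sD(r_0)+C\sup_{r\le s\le r_0}\sC(s),\qquad r\le r_0 .
\end{equation}
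Using it once with a small $\theta$, we find for each $H$ a number $\e_H>0$ such that
\begin{equation}\label{onescale}
\sD(r)\le H,\quad \sC(r)\le\e_H\quad\Longrightarrow\quad |u|\le(\e_Hr)^{-1}\ \text{ in }Q_{\e_Hr}(z).
\end{equation}
The next two lemmas are also known; see \cite{RS} and \cite[\S3.2]{BT}. Short proofs are given in the appendix.

\begin{lemma}\label{lem.persist}
Let $(u_k,p_k)$ be suitable in $Q_r(z)$, with $u_k\to u$ in $L^3$ and $p_k$ bounded in $L^{3/2}$. If $u$ is bounded, then $u_k\to u$ uniformly in $Q_{r/2}(z)$.
\end{lemma}

\begin{lemma}\label{lem.compact}
Let $u_0^k$ be bounded in $M^{2,1}$ and converge to $u_0$ in $L^2_\loc$, and let $u_k\in\cN(u_0^k)$. A subsequence converges in $L^3_\loc(\R^3\times[0,\infty))$ to some $u\in\cN(u_0)$. Its pressures converge in $L^{3/2}_\loc$, up to functions of time.
\end{lemma}

For $R\ge10$ let $D=B_{4R}\times(1/4,1)$ and $\Sigma=B_{4R}\setminus B_R$. Let $Y$ be the Banach space of pairs $(u,p)\in L^3(D)\times L^{3/2}(D)$ such that $p(\cdot,t)$ has mean zero on $\Sigma$. A velocity and a pressure defined on a larger set determine an element $[u]\in Y$, by restriction and subtraction of the mean. Let $\BB$ be the closed unit ball of $\R^m$.

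\begin{proposition}[Test for singularity]\label{prop.test}
Assume {\rm(A)}. There are divergence free $\phi_0,\dots,\phi_m\in C_c^\infty(\R^3)$, numbers $R,\eta,\tau>0$, and a continuous map $\Phi:Y\to\R^m$ with the following properties. For $a\in\BB$ let
\[
\phi^a=\phi_0+\sum_{i=1}^ma_i\phi_i,\qquad \cK_a=\{[u]:u\in\cN(\phi^a)\},\qquad \cK=\bigcup_{a\in\BB}\cK_a .
\]
\begin{enumerate}
\item If $y\in Y$ and $\dist(y,\cK_a)\le\eta$, then $|\Phi(y)-a|<1$.
\item If $y=(u,p)$ is suitable in $D$, $\dist(y,\cK)\le\eta$ and $\Phi(y)=0$, then $(0,1)$ is a singular point of $u$. Moreover, with $C$ independent of $y$,
\begin{equation}\label{typeI}
|u(x,t)|\le C(|x|+\sqrt{1-t})^{-1}\quad\text{in }B_{2R}\times(3/4,1).
\end{equation}
\item Every $u\in\cN(\phi^a)$ is bounded in $\R^3\times(0,3/4+2\tau)$ and in $\{|x|>R+1\}\times(0,1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $U$, $\ell$ and $h$ from Proposition \ref{prop.stable}. We shift time by $1$ and write $V(x,t)=U(x,t-1)$. Let $\rho>0$ be a small parameter. Constants multiplying powers of $\rho$ below do not depend on $\rho$ or $R$.

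\medskip\emph{Step 1: the data.}
Choose $\psi_1,\dots,\psi_m\in X$ so that the vectors $\ell L(U)\psi_i$ form the standard basis of $\R^m$. By density, choose divergence free $\phi_i\in C_c^\infty$ such that $\phi_0$ is within $\rho^2$ of $V(0)$ in $X$, and $\phi_i$ is within $\rho^2$ of $\rho\psi_i$ for $i\ge1$. By \eqref{lip}, the mild solution $u^a$ with datum $\phi^a$ exists on $[0,3/4]$, and
\begin{equation}\label{ua}
\Big\|u^a(3/4)-V(3/4)-\rho\sum_ia_iL(U)\psi_i\Big\|\le C\rho^2 .
\end{equation}
This is the classical solution. For some $\tau\in(0,1/8)$ it is bounded on $[0,3/4+2\tau]$, uniformly in $a$. By weak-strong uniqueness, every $u\in\cN(\phi^a)$ equals $u^a$ on this interval.

Let $u\in\cN(\phi^a)$ and $p=\cR_i\cR_j(u_iu_j)$. On $\R^3\times(0,1)$, $u$ is bounded in $L^2\cap L^{10/3}$ and $p$ is bounded in $L^{3/2}$, uniformly in $a$ and $u$. Use \eqref{LEI} with a cutoff that vanishes in $B_{R/4}$ and equals $1$ outside $B_{R/2}$. For large $R$ this gives $\int_{|x|>R/2}|u(t)|^2=O(1/R)$ for $t<1$. By interpolation, the $L^3$ norm of $u$ on $\{|x|>R/2\}\times(0,1)$ tends to zero. So does the $L^{3/2}$ norm of the part of $p$ generated in this region. The rest of $p$ is $O(|x|^{-3})$ for $|x|>R$. We can therefore fix $R$ so large that, for all $a$ and $u$,
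\begin{equation}\label{tail}
\int_0^1\!\!\int_{|x|>R}|u|^3+|p|^{3/2}\le\rho^6/10,\qquad \|u^a(3/4)\|_{L^6(|x|>R)}\le\rho^2 .
\end{equation}
Lemma \ref{lem.eps} now gives item 3.

\medskip\emph{Step 2: cutting off.}
By Lemma \ref{lem.compact}, the set $\{(a,y):y\in\cK_a\}$ is compact. Let $\mathcal S$ be the set of $(u,p)\in Y$ that are suitable in $D$ and within distance $\eta$ of $\cK$. It is closed, because suitability is preserved under convergence in $Y$. By \eqref{tail} and Lemma \ref{lem.persist}, if $\eta$ is small then the elements of $\mathcal S$ are uniformly bounded in $B_{3R+1}\times(3/4-\tau,3/4+\tau)$ and satisfy
\[
\int_{1/4}^1\int_\Sigma|u|^3+|p|^{3/2}\le\rho^6 .
\]

Let $(u,p)\in\mathcal S$. For $R+1<|x|<4R-1$ define $e(x)$ by
\[
e(x)^3=\int_{1/4}^1\int_{B_1(x)}|u|^3+|p|^{3/2}.
\]
The norms of $e$ in $L^3$ and $L^\infty$ are at most $C\rho^2$. Lemma \ref{lem.eps} and interior estimates for $-\Delta p=\pd_iu_j\pd_ju_i$ give, for $3/4\le t<1$,
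\begin{equation}\label{annulus}
|\nb^ku(x,t)|\le C_ke(x),\qquad
|p(x,t)|+|\nb p(x,t)|\le C\|p(t)\|_{L^{3/2}(B_1(x))}+Ce(x)^2 .
\end{equation}
Let $\Sigma'=\{2R<|x|<3R\}$. Integrating in $x$ and using the equation, we obtain on $\Sigma'\times(3/4,1)$
\begin{equation}\label{annulus2}
\|u\|_{L^\infty_tW^{2,6}_x}+\|p\|_{L^{3/2}_tW^{1,6}_x}+\|\pd_tu\|_{L^{3/2}_tL^6_x}\le C\rho^2 .
\end{equation}

Let $\chi(x)=\chi_1(x/R)$ be a cutoff equal to $1$ near $\overline{B_{2R}}$ and supported in $B_{3R}$. Let $\mathcal B$ be the Bogovskii operator of $\Sigma'$, obtained by scaling from $R=1$ \cite[\S III.3]{Ga}. Since $\int u\cdot\nb\chi=0$, we may define
\[
v=\chi u-\mathcal B(u\cdot\nb\chi),\qquad
g=\pd_tv-\Delta v+\div(v\otimes v)+\nb(\chi p),\qquad
\xi=v(3/4)-V(3/4).
\]
The field $v$ is divergence free, has compact support, and equals $u$ in $B_{2R}$. The force $g$ is supported in $\overline{\Sigma'}$. The map $u\mapsto v$ is bounded on $L^6(\Sigma')$ and on $W^{2,6}(\Sigma')$, uniformly in $R$. So \eqref{annulus2} gives
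\begin{equation}\label{gsmall}
\|g\|_{L^1(3/4,1;L^6)}\le C\rho^2 .
\end{equation}

The pair $(\xi,g)$ depends continuously on $(u,p)\in\mathcal S$. For $\xi$ this follows from Lemma \ref{lem.persist}. For $g$, interpolation with \eqref{annulus} shows that convergence in $Y$ implies convergence of $u$ in $L^3_tC^k_x$ near $\Sigma'$, for every $k$. Interior elliptic estimates then give convergence of $p$ in $L^{3/2}_tW^{1,6}(\Sigma')$, and hence of $\pd_tu$ in $L^{3/2}_tL^6(\Sigma')$.

\medskip\emph{Step 3: the map $\Phi$.}
On $\cK_a$, \eqref{ua} and \eqref{tail} give $\xi=\rho\sum a_iL(U)\psi_i+O(\rho^2)$ in $X$. Thus, for small $\rho$ and after decreasing $\eta$, we have $\|\xi\|+\|g\|\le\delta_1$ on $\mathcal S$. Define
\[
\Phi(u,p)=\rho^{-1}\big(\ell\xi-h(\xi,g)\big)\quad\text{on }\mathcal S,
\]
and extend $\Phi$ continuously to $Y$ by Tietze's theorem. By \eqref{hbound} and \eqref{gsmall}, $|\Phi-a|\le C\rho$ on $\cK_a$. We take $\rho$ small enough at the outset that $C\rho\le1/2$. By compactness, item 1 holds after decreasing $\eta$ once more, with $\Phi$ kept fixed.

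\medskip\emph{Step 4: zeros of $\Phi$.}
Let $(u,p)\in\mathcal S$ and $\Phi(u,p)=0$. By Proposition \ref{prop.stable}, the mild solution $\tilde v$ with force $g$ and datum $v(3/4)$ exists on $[3/4,1)$. Its datum is in $L^2$ and $g\in L^1_tL^2_x$, so $\tilde v$ is a finite energy solution, and it lies in a Serrin class on each $[3/4,t']$ with $t'<1$.

The field $v$ solves the same problem. It satisfies \eqref{LEI} in $B_{2R}$, and by \eqref{annulus} it satisfies the forced local energy equality for $|x|>R+1$. It has compact support and is continuous at $t=3/4$. Hence it satisfies the energy inequality from time $3/4$, and weak-strong uniqueness \cite[Theorem V.1.5.1]{So} gives $v=\tilde v$. Therefore
\begin{equation}\label{close}
\|u(t)-V(t)\|_{L^6(B_{2R})}\le C(1-t)^{-1/4+\beta},\qquad 3/4\le t<1 .
\end{equation}
By \eqref{Omega}, $\|V(t)\|_{L^6(B_r)}\ge c_1(1-t)^{-1/4}-Cr^{-1/2}$. So $\|u(t)\|_{L^6(B_r)}\to\infty$ for every $r>0$, and $(0,1)$ is singular.

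It remains to prove \eqref{typeI}. By Step 2, it suffices to consider $z=(x,t)$ with $|x|<R+2$ and $t>3/4+\tau/2$. Let $r_0=\sqrt{\tau/2}$ and $d=|x|+\sqrt{1-t}$. Since $\|u(s)\|_{L^6(B_{2R})}\le C(1-s)^{-1/4}$, H\"older's inequality gives $\sC(r)\le C$ for $r\le r_0$. By \eqref{Dbound}, $\sD(r)\le H$ for a fixed $H$. If also $r\le d/2$, then $|V|\le2M/d$ in $Q_r(z)$, and \eqref{close} gives
\[
\sC(r)\le C(r/d)^3+Cr^{-1/2}\int_{t-r^2}^t(1-s)^{-3/4+3\beta}\,ds\le C(r/d)^3+Cr^{6\beta}.
\]
Taking $r=\theta d$ with $\theta$ small and fixed, we obtain $|u(z)|\le C/d$ from \eqref{onescale}.
\end{proof}

\section{Prescribed singular points}\label{sec.prescribe}

We use Leray's mollified system
\begin{equation}\label{moll}
\pd_tu-\Delta u+(\cJ u)\cdot\nb u+\nb p=0,\qquad \div u=0,\qquad p=\cR_i\cR_j(u_j\,\cJ u_i).
\end{equation}
In this section $\cJ$ is convolution with a standard mollifier at scale $\e$. For data in $L^2$ the system has a unique global solution, which depends continuously on the datum. If $\e\to0$ and the data converge in $L^2$, then a subsequence of solutions converges in $L^3_\loc\times L^{3/2}_\loc$ to a local energy solution; see the appendix.

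\begin{proof}[Proof of Theorem \ref{thm.prescribe}]
Choose $K\ge1$ so that all $\phi_i$ are supported in $B_K$, and let $\La\ge2K+2$. For a sequence $\ba=(a_j)$ in $\BB$ put
\[
u_0^{\ba}(x)=\sum_jr_j^{-1}\phi^{a_j}\Big(\frac{x-x_j}{r_j}\Big),\qquad
T_ju(x,t)=r_ju(x_j+r_jx,r_j^2t).
\]
Pressures are rescaled accordingly.

\medskip\emph{Step 1: the data.}
Write $B^j=B_{Kr_j}(x_j)$. Suppose that $i\ne j$, $r\le r_i\le r_j$, and $B^i$ and $B^j$ meet a common ball of radius $r$. Then $|x_i-x_j|\le\La r_j$, and \eqref{sparse} gives $r_i\le r_j/\La$. In particular, the radii of the balls $B^j$ that contain a given point are lacunary. It follows that
\begin{equation}\label{square}
|u_0^{\ba}|^2\le C\Big(\sum_jr_j^{-1}1_{B^j}\Big)^2\le C\sum_jr_j^{-2}1_{B^j},
\end{equation}
and likewise for any subfamily of the terms. Integrate over a ball of radius $r$. The terms with $r_j<r$ contribute at most $CNr$, by the packing condition. The other terms that meet the ball are lacunary and contribute at most $Cr$. This proves \eqref{data}. If $\inf r_j>0$, lacunarity also shows that the series converges in $C^\infty_\loc$.

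Now fix $j$ and rescale so that $x_j=0$ and $r_j=1$. Let $r+K\le\La$, and consider the indices $i\ne j$ for which $B^i$ meets $B_r$. By \eqref{sparse}, those with $r_i\le1$ satisfy $\sum r_i\le1/\La$, and the others satisfy $r_i\ge\La$. Hence
\begin{equation}\label{isolated}
\int_{B_r}|T_ju_0^{\ba}-\phi^{a_j}|^2\le C\La^{-1}+Cr^3\La^{-2}.
\end{equation}

\emph{Step 2: the choice of $\La$.}
If $\La$ is large, depending only on $N$, then
\begin{equation}\label{near}
\dist([T_ju],\cK_{a_j})\le\eta\qquad\text{for all $\ba$, all $u\in\cN(u_0^{\ba})$ and all $j$,}
\end{equation}
in the following slightly weakened sense: $\dist([T_ju],\cK)\le\eta$ and $|\Phi([T_ju])-a_j|<1$. Only these two inequalities will be used, and we refer to them as \eqref{near}.

Suppose one of them fails along a sequence of sets, parameters, solutions and indices with $\La\to\infty$. We may assume $a_j\to a$. The rescaled data are bounded in $M^{2,1}$ and converge to $\phi^a$ in $L^2_\loc$, by \eqref{isolated}. By Lemma \ref{lem.compact}, a subsequence of $[T_ju]$ converges to a point of $\cK_a$. This contradicts Proposition \ref{prop.test}.1 and the continuity of $\Phi$.

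\medskip\emph{Step 3: finite sets.}
Let $Z$ have $n$ points, so that $u_0^{\ba}\in C_c^\infty$. Let $u^{\e,\ba}$ solve \eqref{moll} with this datum. For small $\e$ we have $|\Phi([T_ju^{\e,\ba}])-a_j|\le1$ for all $\ba$ and $j$. Otherwise a limit as $\e\to0$ would violate \eqref{near}. Thus the continuous map
\[
\ba\mapsto\big(a_j-\Phi([T_ju^{\e,\ba}])\big)_{j=1}^n
\]
sends $\BB^n$ into itself. By Brouwer's theorem it has a fixed point $\ba^\e$, at which $\Phi([T_ju^{\e,\ba^\e}])=0$ for all $j$.

Let $\e\to0$ along a subsequence. We obtain $\ba$ and $u\in\cN(u_0^{\ba})$ with $\Phi([T_ju])=0$ for all $j$. By \eqref{near} and Proposition \ref{prop.test}.2, each $(x_j,t_j)$ is a Type I point of $u$.

\medskip\emph{Step 4: infinite sets.}
Subsets of $Z$ satisfy the same hypotheses. Apply Step 3 to the first $n$ points, and pass to a subsequence along which each parameter $a_j$ converges as $n\to\infty$. By \eqref{square} and dominated convergence, the data converge in $L^2_\loc$ to some $u_0^{\ba}$. Lemma \ref{lem.compact} gives a limit $u\in\cN(u_0^{\ba})$, and $\Phi([T_ju])=0$ for all $j$ by continuity. We conclude as in Step 3.

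\medskip\emph{Step 5: equal times.}
Let all $t_j=1$, so that the points $x_j$ are $\La$-separated. In view of \eqref{typeI}, it suffices to bound $u$ uniformly on
\[
\mathcal O=\big(\R^3\times(0,1)\big)\setminus\bigcup_jB_{2R}(x_j)\times(3/4,1)
\]
when $\La$ is large. The data are uniformly bounded, so \cite[Theorem 1.2]{BT} gives a bound for $t\le s_0$, with $s_0>0$ fixed.

If no uniform bound holds, there are solutions $u_k$ with $\La_k\to\infty$, and points $(y_k,s_k)\in\mathcal O$ with $s_k\ge s_0$, such that $|u_k|>k$ on a set of positive measure in each neighborhood of $(y_k,s_k)$. Translate $y_k$ to the origin and pass to a subsequence with $s_k\to s$. The data converge in $L^2_\loc$ either to $0$ or to some $\phi^a(\cdot-y)$. In the first case the limit solution is zero, by Lemma \ref{lem.apriori}. In the second case $s\le3/4$ or $|y|\ge2R$, and by Proposition \ref{prop.test}.3 the limit solution is bounded near $(0,s)$ in $\R^3\times(0,1)$. Both cases contradict Lemma \ref{lem.persist}.
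\end{proof}

\begin{remark}
Steps 2 and 3 also apply to the data $b+r^{-1}\phi^a(\cdot/r)$, where $b\in C_c^\infty$ is divergence free and $r$ is small. Indeed, the rescaled data are bounded in $M^{2,1}$ and tend to $\phi^a$ in $L^2_\loc$ as $r\to0$. So, under (A), smooth compactly supported data that blow up are dense among divergence free fields in $L^2$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm.packing}]
We claim that there is $c>0$, depending only on $\|u_0\|_{M^{2,1}}$, such that
\[
\int_{Q_{r/2}(z)}|\nb u|^2\ge cr\quad\text{at every singular point }z=(x,r^2).
\]
Otherwise, after rescaling, there are solutions $u_k$ with data bounded in $M^{2,1}$, singular at $(0,1)$, and with $\nb u_k\to0$ in $L^2(Q_{1/2}(0,1))$. By Lemma \ref{lem.apriori} and the Aubin-Lions lemma, a subsequence converges in $L^3(Q_{1/2}(0,1))$, with bounded pressures. The limit is independent of $x$ and lies in $L^\infty_tL^2_x$, so it is bounded. This contradicts Lemma \ref{lem.persist}.

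The cylinders $Q_{r_j/2}(x_j,t_j)$ are disjoint. Indeed, if two of them meet and $r_i\le r_j$, then $|x_i-x_j|\le r_j$. By \eqref{sparse}, $t_i\le t_j/4$, so their time intervals are disjoint. Summing the claim and using Lemma \ref{lem.apriori} at a large multiple of $r$, we get
\[
c\sum_{|x_j-x|<r,\ r_j<r}r_j\le\int_0^{r^2}\!\!\int_{B_{2r}(x)}|\nb u|^2\le C\min\{r,\|u_0\|_{L^2}^2\}.\qedhere
\]
\end{proof}

\section{Discretely self-similar solutions}\label{sec.dss}

Here we must solve for the parameter $a$ and for the solution together. We use \eqref{moll} with $\cJ$ the mollifier at scale $\e\sqrt t$, so that the system is scale invariant.

\begin{proof}[Proof of Theorem \ref{thm.dss}]
Fix $x_*$ with $|x_*|=2K$, and let $f^a=\phi^a(\cdot-x_*)$ and $Tu=u(\cdot+x_*,\cdot)$. For $\la>3$ set
\[
u_0^a(x)=\sum_{k\in\Z}\la^{-k}f^a(\la^{-k}x),\qquad b(x)=b^a(x)=\sum_{k\ge1}\la^{-k}f^a(\la^{-k}x).
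\]
The terms have disjoint supports. So $u_0^a$ is $\la$-DSS, smooth away from the origin, and bounded by $C/|x|$. By scaling,
\begin{gather*}
\|b\|_{L^\infty}\le C\la^{-1},\qquad \|b\|_{L^4}\le C\la^{-1/4},\qquad \|\nb b\|_{L^\infty}\le C\la^{-2},\\
\|\nb b\|_{L^2}\le C\la^{-1/2},\qquad \|\Delta b\|_{L^2}\le C\la^{-3/2}.
\end{gather*}

\emph{Step 1: one period.}
Let $\mathcal H$ be the set of divergence free $\zeta$ with $\|\zeta\|_{L^2}\le\la^{-1/4}$. With the weak topology it is compact, convex and metrizable. For $(a,\zeta)\in\BB\times\mathcal H$, solve \eqref{moll} on $[\la^{-1},\la]$ in the form $u=b+W$, with $W(\la^{-1})=f^a+\zeta$. The equation for $W$ is
\[
\pd_tW-\Delta W+\cJ(b+W)\cdot\nb W+\cJ W\cdot\nb b+\nb p=\Delta b-\cJ b\cdot\nb b .
\]
It has a unique solution in the energy class, and
\begin{equation}\label{Wenergy}
\frac12\frac d{dt}\|W\|_{L^2}^2+\|\nb W\|_{L^2}^2\le C\la^{-2}\|W\|_{L^2}^2+C\la^{-3/2}\|W\|_{L^2}.
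\end{equation}
Hence, uniformly in $\la$, $\e$, $a$ and $\zeta$,
\begin{equation}\label{Wbound}
\sup_{\la^{-1}\le t\le\la}\|W(t)\|_{L^2}^2+\int_{\la^{-1}}^{\la}\|\nb W\|_{L^2}^2\,dt\le C .
\end{equation}
Let $\zeta'(x)=\la W(\la x,\la)$. Then $\|\zeta'\|_{L^2}\le C\la^{-1/2}$, so $\zeta'\in\mathcal H$ for large $\la$.

If $\la$ is large and $\e$ is small, then for all $(a,\zeta)$
\begin{equation}\label{near2}
\dist([Tu],\cK)\le\eta,\qquad |\Phi([Tu])-a|<1 .
\end{equation}
To see this, take any sequence with $\la\to\infty$, $\e\to0$ and parameters converging to $a$. Then $b\to0$ in $L^4\cap W^{1,\infty}$ and $W(\la^{-1})\to f^a$ in $L^2$. By \eqref{Wenergy}, \eqref{Wbound} and the appendix, a subsequence converges to an element of $\cN(f^a)$. So $[Tu]$ converges to a point of $\cK_a$, and \eqref{near2} follows from Proposition \ref{prop.test}.1.

\medskip\emph{Step 2: the fixed point.}
Fix such $\la$ and $\e$. The map
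\[
(a,\zeta)\mapsto\big(a-\Phi([Tu]),\ \zeta'\big)
\]
sends $\BB\times\mathcal H$ into itself. It is continuous. Indeed, if $a_k\to a$ and $\zeta_k\rightharpoonup\zeta$, then the compactness argument of the appendix and uniqueness for the mollified system give $[Tu_k]\to[Tu]$ in $Y$ and $W_k(\la)\rightharpoonup W(\la)$. By the Schauder-Tychonoff theorem there is a fixed point.

At the fixed point $\Phi([Tu])=0$. Since $\la b(\la x)=b(x)+f^a(x)$, we also have $u(x,\la^{-1})=\la u(\la x,\la)$. So $u$ extends to a $\la$-DSS solution $u^\e$ of \eqref{moll} on $(0,\infty)$. The extension is continuous in $L^2_\loc$ and satisfies the local energy equality of the mollified system.

\medskip\emph{Step 3: the limit.}
We have $u_0^a-b\in L^2$ and $\nb b\in L^2$. Rescaling \eqref{Wbound} and summing over periods gives
\begin{equation}\label{dssbound}
\|u^\e(t)-u_0^a\|_{L^2}^2+\int_0^t\|\nb u^\e\|_{L^2}^2\,ds\le C_\la\sqrt t,\qquad t>0 .
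\end{equation}
Thus $u^\e-b$ is bounded in the energy class on every interval $(0,t)$. Let $\e\to0$ along a subsequence on which the parameters converge to some $a$. By the appendix, $u^\e$ converges to a $\la$-DSS suitable solution $u$ with $p=\cR_i\cR_j(u_iu_j)$. The bound \eqref{dssbound} passes to the limit, so $u\in\cN(u_0^a)$.

We still have $\Phi([Tu])=0$ and $\dist([Tu],\cK)\le\eta$. By Proposition \ref{prop.test}.2, $(x_*,1)$ is a Type I point. So are its images under the scaling.
\end{proof}

\section{Localization}\label{sec.equiv}

\begin{proof}[Proof of Theorem \ref{thm.equiv}]
Each of 3, 4 and 5 implies 1, by translation and scaling. Statement 2 implies 3 by Theorem \ref{thm.prescribe} with $Z=\{(0,1)\}$, and it implies 5 by Theorem \ref{thm.dss}.

\medskip\emph{1 implies 2.}
With a bounded force, the pressure estimate in Lemma \ref{lem.eps} holds with an extra term $C\theta^{-2}r^{9/2}$. Also, smallness of $\sC(r)+\sD(r)$ at a sufficiently small scale still implies regularity \cite{CKN,LS}. The Type I bound gives $\sC(r)\le C$ at the origin for small $r$. As in \eqref{Dbound}, $\sD(r)\le C$. As in \eqref{onescale}, $\liminf_{r\to0}\sC(r)>0$, because the origin is singular.

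The rescaled fields $ru(rx,r^2t)$ obey the same Type I bound. Their pressures are locally bounded in $L^{3/2}$, and their forces tend to zero uniformly. By the local energy inequality and the Aubin-Lions lemma, a subsequence converges almost everywhere to a solution $U$ of \eqref{NS} in $\R^3\times(-\infty,0)$ with $|U|\le M(|x|+\sqrt{-t})^{-1}$. This majorant is in $L^3(Q_1(0,0))$, so $U\ne0$ by dominated convergence. Since $U\in L^\infty_\loc(-\infty,0;L^6)$, it is a mild solution \cite{FJR}.

\medskip\emph{2 implies 4.}
For $l>2K$, extend $\phi^a$ with period $l$ in each variable. Let $u$ be the periodic solution of the mollified system at scale $\e$ with this datum, the pressure being periodic. Its energy and dissipation on the cell $\mathcal C=[-l/2,l/2]^3$ are bounded by $\|\phi^a\|_{L^2}^2$. On $\frac32\mathcal C$, the kernel of the periodic operator $\cR_i\cR_j$ differs from that on $\R^3$ by $O(l^{-3})$. Hence
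\[
p=\cR_i\cR_j(1_{\mathcal C}\,u_j\,\cJ u_i)+O(l^{-3})\quad\text{in }B_{l/4}.
\]
By the appendix, any sequence with $l\to\infty$, $\e\to0$ and parameters converging to $a$ has a subsequence along which $[u]$ converges to a point of $\cK_a$. So $\dist([u],\cK)\le\eta$ and $|\Phi([u])-a|<1$ for all $a$, when $l$ is large and $\e$ is small.

Fix such an $l$. Brouwer's theorem gives $a^\e$ with $\Phi([u])=0$. As $\e\to0$ we obtain a periodic suitable solution with smooth datum. It has a Type I point at $(0,1)$ by Proposition \ref{prop.test}.2.
\end{proof}

\section{Proof of the corollary}\label{sec.cor}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\La$ correspond to $N=3$ in Theorem \ref{thm.prescribe}, and let $\la=\La+1$. Each set below is $\La$-sparse and has $\|Z\|\le3$.

1. Take $Z=\{(0,\la^{2k}):k\ge0\}$. The datum is smooth, and \eqref{data} gives $|u_0|\le C(1+|x|)^{-1}$.

2. Take $Z=\{(x_k,\la^{-2k}):k\ge0\}$ with $\{x_k\}$ dense in $\R^3$. By \eqref{data}, $u_0\in L^2$, so $u$ is a Leray-Hopf solution. Also $|u_0|\le C\la^k$ outside $\bigcup_{i>k}B_{K\la^{-i}}(x_i)$, a set of measure at most $C\la^{-3k}$. Since $u_0$ vanishes outside a set of finite measure, $u_0\in L^{3,\infty}$.

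3. Take $Z=\{(k\la e_1,1):k\in\Z\}$ and use \eqref{sametime}.
\end{proof}

\section{Appendix: Compactness}

\begin{proof}[Proof of Lemma \ref{lem.persist}]
Take $r=1$. For centers in $Q_{3/4}(z)$ and $s\le1/4$, the quantities associated with $u_k$ satisfy
\[
\sC(s)\le Cs^3\|u\|_{L^\infty}^3+Cs^{-2}\|u_k-u\|_{L^3}^3 .
\]
By \eqref{Dbound} there is $H$ such that, for each fixed $s$, $\sD(s)\le H$ when $k$ is large. Choose $s$ so small that also $\sC(s)\le\e_H$ for large $k$. As in \eqref{onescale}, Lemma \ref{lem.eps} then bounds $u_k$ and its spatial derivatives in $Q_{3/4}(z)$. By the pressure equation, $\nb p_k$ is bounded in $L^{3/2}_tL^\infty_x(Q_{1/2}(z))$, and therefore so is $\pd_tu_k$. The Arzel\`a-Ascoli theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.compact}]
Lemma \ref{lem.apriori}, with $r$ large, gives uniform local energy and pressure bounds on every finite time interval. The equation then bounds $\pd_tu_k$ in $L^{3/2}_tW^{-1,3/2}_{\loc}$. So a subsequence converges weakly in $L^2_\loc$, locally uniformly in time. By the Aubin-Lions lemma and the $L^{10/3}_\loc$ bound, it converges strongly in $L^3_\loc$.

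In the pressure formula of Definition \ref{def}, the region $|y-x_0|>s$ contributes $O(1/s)$, uniformly in $k$. The remaining part converges in $L^{3/2}$ by the Calder\'on-Zygmund inequality. Thus the pressures converge, and the formula holds in the limit. Finally, \eqref{LEI} holds for $u_k$ up to $t=0$, with the additional term $\int|u_0^k|^2\phi(\cdot,0)$, and it passes to the limit in this form. Together with weak continuity, it gives $u(t)\to u_0$ in $L^2_\loc$.
\end{proof}

\emph{Limits of mollified solutions.}
Let $u_k=b_k+W_k$ solve \eqref{moll}. Assume that $W_k$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$ on bounded time intervals, and that $b_k$ is independent of time and converges in $L^4\cap W^{1,\infty}$. The argument above gives a subsequence along which $u_k$ and $\cJ u_k$ converge in $L^3_\loc$. On a fixed ball, the part of the pressure generated in $|y|>s$ is $O(s^{-3/2})$, because $\cJ u_k\otimes u_k$ is bounded in $L^1+L^2$. Hence the pressures converge in $L^{3/2}_\loc$.

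If $\e$ is fixed, the limit solves \eqref{moll}. If $\e\to0$, the limit solves \eqref{NS} with $p=\cR_i\cR_j(u_iu_j)$, and the local energy equality for \eqref{moll} gives \eqref{LEI}. The limit is then a local energy solution, provided it attains its datum in $L^2_\loc$. This is the case if $b_k\to0$, the initial times tend to $0$, and the initial values of $W_k$ converge in $L^2$ to $u_0$. Indeed, the limit is weakly continuous, and the energy estimate gives $\|u(t)\|_{L^2}\le\|u_0\|_{L^2}$. The same proof applies to periodic solutions restricted to expanding cells.

\end{document}
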